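# A Deterministic Polynomial-Time Approximation Scheme for Zero-Field Ising Models up to the Spectral Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** The partition function of an Ising model can be approximated by Markov chain Monte Carlo when the eigenvalues of the interaction matrix lie in an interval of length less than one. Beyond this threshold the problem is NP-hard. We show that, in zero field, randomness is not needed. There is a deterministic fully polynomial-time approximation scheme up to the threshold, with no restriction on the degrees, signs or relative sizes of the interactions. The main tool is a general result on products of matrix contractions. If $k$ of the factors are diagonal matrices of random signs, then the expected product can be computed deterministically within $\varepsilon$ in time polynomial in the input size, $2^k$ and $1/\varepsilon$. The method also approximates the permanent of any complex matrix that is close to the identity in operator norm.

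## 1 Introduction

The Ising model is the standard description of binary variables with pairwise interactions. It is used in statistical physics, spatial statistics and the analysis of neural recordings. Its likelihood involves a normalizing constant, the partition function, which is #P-hard to evaluate exactly. One therefore asks for an estimate within a factor $e^{\pm\varepsilon}$. A deterministic algorithm that provides it in time polynomial in the input length and $1/\varepsilon$ is called a fully polynomial-time approximation scheme (FPTAS).

For randomized algorithms, the tractable range is known in terms of the *spectral width* $\lambda_{\max}(J)-\lambda_{\min}(J)$ of the interaction matrix $J$. Building on Bauerschmidt and Bodineau (2019), Eldan et al. (2022) proved that Glauber dynamics mixes rapidly when the width is below one, which yields a randomized scheme. Galanis et al. (2024), confirming a conjecture of Kunisky (2024), proved that approximation is NP-hard at every fixed width above one.

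Deterministic methods have not covered this range. Correlation decay (Weitz, 2006) and Taylor interpolation (Barvinok, 2016; Patel and Regts, 2017) enumerate local structures, and their polynomial running time relies on bounded degree. Recent work removes that restriction in particular cases. Yin and Zhang (2026) give an FPTAS for a uniform coupling on any graph in the tree-uniqueness regime, where the total absolute interaction at a vertex is bounded. Yi (2026) gives one for $n$ spins with couplings of size $O(1/n)$, under a one-sided spectral condition. For independent Gaussian couplings, Bencs et al. (2025) prove zero-freeness, and polynomial-time algorithms are due to Harbuzova, Lepsveridze, Majid and Moitra and to Schmidhuber and Zlokapa (see the review in Yin and Zhang, 2026). None of these results applies to $J=0.49H/\sqrt n$ with $H$ a symmetric Hadamard matrix, for example. To the best of our knowledge, the existence of an FPTAS under the spectral condition alone has remained open.

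Apart from the degrees, there is a second difficulty. Interpolation needs Taylor coefficients up to order $k\asymp\log(n/\varepsilon)$, and under a spectral condition these are small only because of cancellation. A coefficient has $n^{\Theta(k)}$ terms, which fall into $k^{\Theta(k)}$ types of diagram. Even a polynomial-time algorithm for each diagram would therefore not give an FPTAS.

We overcome both difficulties by writing each coefficient in terms of $2^{O(k)}$ expected matrix products with $O(k)$ random diagonal factors, and by computing such expectations with an overhead of only $2^{O(k)}$. The computation repeatedly halves the number of random factors. The logarithms of the costs of the successive halvings form a convergent series.

The rest of the article is arranged in five sections. Section 2 defines the objects of study. The algorithm for matrix products is presented in Section 3, and the approximation scheme is constructed in Section 4. Section 5 treats permanents, and Section 6 concludes. Proofs and algorithmic details are in the appendices.

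## 2 Model

### 2.1 Ising models under a spectral condition

For a symmetric $n\times n$ matrix $J$, the normalized zero-field partition function is
$$
Z(J)=2^{-n}\sum_{x\in\{\pm1\}^n}\exp(x^\top Jx/2).
$$
Since $Z(J+cI)=e^{cn/2}Z(J)$, a matrix of spectral width below one can be shifted so that $\|J\|<1/2$. Here $\|\cdot\|$ is the operator norm. All inputs are rational, running times count bit operations, and norm bounds on inputs are promises.

### 2.2 Matrix products with binary inputs

A *sign* is a $\{\pm1\}$-valued random variable. Distinct signs are independent, and each has a specified rational mean.

**Definition 2.1.** A *program* is an expression $f=(A_1A_2\cdots A_L)_{11}$, where the $A_t$ are real $d\times d$ matrices with $\|A_t\|\le1$. Each factor is either *fixed*, meaning that it involves no signs, or a *query* $\operatorname{diag}(x_{i(1)},\dots,x_{i(d)})$. A sign may be read by any number of queries. The *size* of $f$ is the length of its description.

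The recursion in Section 3 requires two extensions of this definition.

First, a program may have *parameters*. These are further independent random variables, each uniform on a finite set. Each parameter is assigned at most two disjoint intervals of positions in $\{1,\dots,L\}$. A fixed factor, or the labels $i(1),\dots,i(d)$ of a query, may depend on the parameters whose intervals contain its position. This dependence is listed explicitly. The program has *load* at most $\ell$ if, at every position, these parameters have at most $2^\ell$ joint values. When a factor is replaced by several consecutive factors, they inherit its intervals, so the load is unchanged.

Second, some queries may be *open*. They read only a separate family $s$ of signs, which no other query reads. The remaining queries are called *random*. We write $\bar f(s)$ for the expectation of $f$ over everything except $s$. Its degree in $s$ is at most the number of open queries. Norms $\|\cdot\|_p$ of functions of $s$ refer to fair signs.

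The product of two programs is a program, obtained by inserting the factor $e_1e_1^\top$ between them. The *mass* of a linear combination with coefficients $c_l$ is $\sum_l\max(1,|c_l|)$.

## 3 Computation of Expectations

### 3.1 Decomposition

We begin by replacing a sign that is shared by $G$ parts of a program with signs that are each shared by only two parts.

**Lemma 3.1.** *Let $x$ be a sign with cumulants $\kappa_\ell$, and let $\omega_{g,h,\ell}$ be fair signs, for $1\le g<h\le G$ and $1\le\ell\le G$. Put $I_{g,1}=1$, $I_{g,\ell}=\sum_{g'<g}\omega_{g',g,\ell-1}$ for $\ell>1$, and*
$$
Y_g=G\sum_{\ell=1}^G I_{g,\ell}\Big(\kappa_\ell G^{-\ell}+\sum_{h>g}\omega_{g,h,\ell}\Big).
$$
*Then $\mathbb E\prod_{g\in S}Y_g=\mathbb E\,x^{|S|}$ for every $S\subseteq\{1,\dots,G\}$. Each $Y_g$ is a sum of at most $G^3$ monomials of degree at most two, with coefficients bounded by $G$ in absolute value.*

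Applying this with one part for each query gives an algorithm for programs with few queries. It uses the greedy form of Maurey's sparsification lemma (Pisier, 1981), which Yin and Zhang (2026) also use for deterministic counting.

**Lemma 3.2.** *The expectation of a program with $K$ queries and load $\ell$ can be computed deterministically within $\varepsilon$ in time polynomial in its size, $2^\ell$, $K^K$ and $1/\varepsilon$.*

The next lemma describes a change of means. Suppose that a family $x$ of signs is read by at most $k$ queries of $f$, and that these queries read nothing else. Holding everything else fixed, let $M_f(m)$ be the average of $f$ when $x$ has mean vector $m$. It is a multilinear polynomial, and so it is defined for all real $m$.

For $m_i\in[-1,1]$, take independent variables as follows: $\sigma_i$ is a sign with mean $m_i$, $\beta_i$ is Bernoulli$(a)$, $\nu_i$ is a sign with mean $b$, and $\upsilon_i$ is uniform on $[-1,1]$. For a set $T$ of queries of $x$, define $f_T$ by replacing $x_i$ with $y_i\beta_i\nu_i$ in the queries of $T$, and with $(1-\beta_i)\sigma_i+\beta_i\upsilon_i$ in the others.

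**Lemma 3.3.** *For every real vector $y$,*
$$
M_f(m+y)=\sum_T\,[a^{|T|}b^{|T|}]\;\mathbb E f_T, \tag{1}
$$
*where the brackets denote coefficient extraction. Moreover:*

*(i) The term indexed by $T$ is a linear combination of expected products, with absolute coefficients summing to $2^{O(k)}$. In each product, every query of $x$ is replaced by at most two queries, together with a diagonal factor of $y_i$'s if the query is in $T$. The new signs have means $m_i$ or multiples of $1/k$.*

*(ii) For an integer $B\ge2k$, only $(B/k)^{O(k)}$ products remain after deleting coefficients of total absolute value $2^{O(k)-100B}$.*

These three lemmas are proved in Appendices A–C.

### 3.2 Recursive approximation

Let $G_0\ge2^{32}$ be a sufficiently large absolute constant, and let $B$ be sufficiently large in terms of $G_0$. Both are powers of two. Set
$$
G_j=2^jG_0,\qquad k_j=B/G_j,\qquad q_0=60\lceil\sqrt B\rceil,
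$$
and let $j_*$ be the first $j$ with $G_j\ge\log_2B$. A program has *level $j$* if it has dimension at most $2^B$, at most $k_j$ random queries, at most $2^jq_0$ open queries, and load at most $(3-2^{-j})B$.

A program of level $j_*$ has at most $2B/\log_2B$ queries, so the factor $K^K$ in Lemma 3.2 is $2^{O(B)}$. A linear combination of functions $\bar f$, with each $f$ of level $j_*$, is called a *short sum*.

**Lemma 3.4.** *There are numbers $S_j\le2^B$ for which the following holds. Given a program $f$ of level $j\le j_*$ and size $2^{O(B)}$, one can compute deterministically, in time $2^{O(B)}$, a short sum $\tilde f$ and at most $S_j$ further short sums, called tests. Each of these sums has mass at most $S_j$, and*

*(i) every test $\psi$ satisfies $\|\psi\|_2\le2^{-40B}$;*

*(ii) if $s$ passes the tests, meaning that $|\psi(s)|\le2^{-30B}$ for all of them, then $|\bar f(s)-\tilde f(s)|\le S_j2^{-52B}$.*

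The algorithm and its proof are given in Appendix D. It cuts the program into segments and replaces most of the signs by short tables of sample values. As in the quadrature rules of Smolyak (1963), the neglected terms contain products of several errors. Each error therefore has to be certified only to a lower accuracy, which prevents the required accuracy from growing with the level. The certificates are themselves programs with fewer random queries. The tests keep an approximation valid when $s$ is chosen with its help.

**Theorem 3.5.** *For a program with $k$ queries, as in Definition 2.1, $\mathbb Ef$ can be computed deterministically within $\varepsilon$ in time polynomial in its size, $2^k$ and $1/\varepsilon$.*

**Remark 3.6.** The acceptance probability of an explicitly given quantum algorithm making $k$ phase queries is a program with $2k$ queries. Theorem 3.5 approximates its average over a random input in polynomial time when $k$ is logarithmic in the dimension.

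## 4 Construction of the Approximation Scheme

For a square matrix $A$, define
$$
P_\alpha(A)=\sum_{\mathcal F}\ \prod_{\pi\in\mathcal F}\Big(\alpha\prod_{(a,b)\in\pi}A_{ab}\Big),
$$
where $\mathcal F$ ranges over families of vertex-disjoint directed cycles, loops included. The Ising partition function is a limit of such polynomials with $\alpha=1/2$. The following lemma connects them with programs. Its proof, in Appendix F, uses the layers of a heap of cycles (Cartier and Foata, 1969; Viennot, 1986).

**Lemma 4.1.** *There is an absolute constant $C$ such that, for $\alpha\in\{1/2,1\}$ and $k\ge1$,*
$$
[z^k]\log P_\alpha(zA)=\sum_l c_l\,\mathbb E\operatorname{tr}(D_{l,1}A\,D_{l,2}A\cdots D_{l,k}A).
$$
*The combination has mass at most $C^k$, and each $D_{l,t}$ is a product of at most five queries. It does not depend on the entries of $A$, and it can be constructed in time polynomial in $2^k$ and the dimension.*

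Convergence of the Taylor series is provided by the next lemma. The proof, in Appendix G, applies first-order differential operators one at a time, in the manner of the barrier argument of Marcus et al. (2015).

**Lemma 4.2.** *If $J$ is complex symmetric and $\|J\|<1/2$, then $Z(J)\neq0$.*

Together with Theorem 3.5 and Taylor interpolation (Barvinok, 2016), these lemmas give the main result. It is proved in Appendix H.

**Theorem 4.3.** *Let $\gamma,\varepsilon\in(0,1)$, and let $J$ be a rational symmetric $n\times n$ matrix with $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\gamma$. Then $\log Z(J)$ can be computed deterministically within $\varepsilon$ in time $(2n/(\gamma\varepsilon))^{O(1/\gamma)}$ times a polynomial in the input length. In particular, there is an FPTAS for every fixed $\gamma$.*

**Remark 4.4.** By Galanis et al. (2024), the threshold one cannot be increased unless P = NP. An external field $h$ is covered whenever the bordered matrix $\begin{pmatrix}J&h\\h^\top&0\end{pmatrix}$ satisfies the hypothesis. Arbitrary fields are not covered.

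## 5 Application to Permanents

Since $P_1(A)=\operatorname{per}(I+A)$, the same method applies to permanents. No condition on the signs or on the absolute row sums is required.

**Theorem 5.1.** *There is an absolute constant $c>0$ such that, for every $n\times n$ matrix $A$ over $\mathbb Q(i)$ with $\|A\|\le c$, a logarithm of $\operatorname{per}(I+A)$ can be computed deterministically within $\varepsilon$ in time polynomial in the input length and $1/\varepsilon$.*

## 6 Summary and Concluding Remarks

For zero-field Ising models, deterministic and randomized polynomial-time approximation reach the same spectral threshold. The result rests on a general algorithm for expected matrix products, whose cost is single exponential in the number of random factors.

Two questions remain. First, the randomized algorithms allow arbitrary external fields. Fields add open paths to the cycle expansion, and we do not know how to represent these by contractions. Second, the exponent of our running time is very large, and a practical algorithm would need a more economical recursion.

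# Appendices

## A Proof of Lemma 3.1

Expand the product. Each $g\in S$ chooses a rank $\ell$, an incoming sign if $\ell>1$, and either an outgoing sign or the factor $\kappa_\ell G^{-\ell}$. A term survives exactly when every chosen sign $\omega_{g,h,\ell}$ is chosen both by $g$, with rank $\ell$, and by $h$, with rank $\ell+1$.

The surviving terms therefore correspond to partitions of $S$, with each block listed in increasing order. A block of size $\ell$ contributes $G^\ell\kappa_\ell G^{-\ell}=\kappa_\ell$, and the identity is the moment–cumulant formula. Finally, $|\kappa_\ell|\le\sum_\pi(|\pi|-1)!\le\ell^\ell\le G^\ell$, where $\pi$ ranges over partitions of $\ell$ elements. ∎

## B Proof of Lemma 3.2

Apply Lemma 3.1 with $G=K$, independently to each sign $x_i$, and replace $x_i$ by $Y_{i,g}$ in the $g$th query. The expectation is unchanged. Expanding the $Y$'s gives a combination of programs of mass $K^{O(K)}$, where coefficients depending on $i$ are absorbed into fixed diagonal factors. Call $\{\omega_{i,g,h,\ell}\}_{i,\ell}$ a *class*. In each resulting program, a class is read by at most two queries. We treat these programs separately.

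*Elimination.* The *last position* of a parameter is the right end of its last interval. The last position of a sign is the last query of its class. Starting from $e_1^\top$, multiply by $A_1,A_2,\dots$ in turn. After multiplying by $A_t$, average over the variables with last position $t$, one at a time. Both operations are contractions for row-vector-valued functions in $L^2$ of the remaining variables.

We represent the current function by an average of $M$ *atoms*. An atom is $e_1^\top A_1\cdots A_t$ with values assigned to the eliminated variables, so it has norm at most one. An averaging step produces a convex combination $v=\sum_ap_av_a$ of at most $2^{\ell+1}M$ atoms. For every function $R$,
$$
\sum_ap_a\|R+v_a-v\|_2^2\le\|R\|_2^2+1 .
$$
Hence $M$ greedy choices give an average of $M$ atoms within $M^{-1/2}$ of $v$. The errors add, so polynomially large $M$ suffices.

*Inner products.* The greedy choices require the inner products of pairs of atoms at position $t$. Condition on the remaining parameters that have an interval containing $t$. There are at most $2^\ell$ joint values. If $A_t$ is a query, its class occurs in at most four factors of the two atoms. Write each of these factors as $\sum_ix_i\Pi_i$, with diagonal projections $\Pi_i$, and expand. This gives polynomially many terms, and the expectation of the signs in each term is explicit.

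Every other remaining parameter has at most one interval in $[1,t]$, and every other remaining class has at most one query there. Start from $X=e_1e_1^\top$ and apply $X\mapsto A_u^\top XA_u'$ for $u=1,\dots,t$, where $A_u$ and $A'_u$ are the factors of the two atoms. Store $X$ for each value of the parameters whose intervals contain $u$. Average over a parameter when its interval ends, and over a class at its query. The final trace is the inner product. All rational numbers involved have polynomial length. ∎

## C Proof of Lemma 3.3

By linearity, consider one monomial of $f$, that is, one choice of diagonal entry from each query. The expectation over $\nu$ equals $b^{|T|}$ if the queries of $T$ carry distinct indices $i$. Otherwise it is a lower power of $b$. Thus only distinct indices survive.

Each of these $|T|$ indices contributes a factor $a$, so extracting $a^{|T|}$ sets $a=0$ at all other indices. Now sum over $T$. An index that occurs $r\ge1$ times contributes
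$$
\mathbb E\sigma_i^r+r\,y_i\,\mathbb E\upsilon_i^{r-1}.
$$
This equals $1$ for even $r$ and $m_i+y_i$ for odd $r$, which proves (1).

The polynomial $\mathbb Ef_T$ has degree at most $k$ in each of $a$ and $b$. Extract its coefficient by Lagrange interpolation at $0,1/k,\dots,1$. In each variable, the absolute weights sum to at most
$$
\sum_{l=0}^k\frac{(2k)^k}{l!\,(k-l)!}\le(4e)^k.
$$
Write $\beta_i=(1+\beta_i')/2$ with $\beta'_i$ a sign, and $\upsilon_i=\sum_{l\ge1}2^{-l}\xi_{i,l}$ with fair signs $\xi_{i,l}$. Expanding each query gives (i).

For (ii), delete the terms in which the chosen indices $l$ sum to more than $200B$. Their dyadic weights sum to at most $2^{-100B}(\sum_l2^{-l/2})^k\le3^k2^{-100B}$. At most $\binom{200B}{k}$ choices of these indices remain. ∎

## D Algorithm and Proof of Lemma 3.4

We use two published inequalities.

- (Bonami; see O'Donnell, 2014, Chapter 9.) A polynomial $p$ of degree at most $r$ in fair signs satisfies $\|p\|_4\le3^{r/2}\|p\|_2$. By Hölder's inequality, it follows that $\|p\|_2\le3^r\|p\|_1$.
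- (Finner, 1992.) If $g_1,\dots,g_r\ge0$ are functions of independent variables, and each variable is an argument of at most two of them, then $\mathbb E\prod_ig_i\le\prod_i(\mathbb Eg_i^2)^{1/2}$.

The proof is by downward induction on $j$. At level $j_*$, return $\tilde f=\bar f$ with no tests, and put $S_{j_*}=1$.

Let $j<j_*$, and write $G=G_j$, $k=k_j$ and $\delta=2^{-\lceil\sqrt B\rceil}$. Implied constants in exponents do not depend on $G_0$ or $j$. Since $G<\log_2B$, the quantities $G^2$, $\sqrt B$ and $2^jq_0$ are all $o(k)$. Since $k=B/G$, each bound $G^{O(k)}$ below is at most $2^B$ when $G_0$ is large.

We first record a consequence of the induction hypothesis. Let $u$ be a combination, of mass at most $2^B$, of functions $\bar f$ of level $j+1$. Applying the algorithm term by term gives a short sum $\tilde u$ and at most $2^{2B}$ tests. Then
$$
|u(s)-\tilde u(s)|\le2^{-50B}\ \text{ if $s$ passes these tests},\qquad \|u-\tilde u\|_2\le2^{-49B}. \tag{2}
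$$
The first bound is immediate from (ii). By (i) and Chebyshev's inequality, some test fails with probability at most $2^{-18B}$. The polynomial $p=u-\tilde u$ has degree at most $B/2$, so
$$
\|p\|_2^2\le2^{-100B}+2^{-9B}\|p\|_4^2\le2^{-100B}+2^{-9B}3^{B/2}\|p\|_2^2 .
$$
This gives the second bound.

### Step 1: Sharing each sign between at most two segments

Cut $f$ into $G$ consecutive nonempty *segments*, each with at most $k/G$ random queries. Identity factors may be inserted for this purpose.

Let $f'$ be the program in which segment $g$ reads its own copy $x_{i,g}$ of each random sign $x_i$. Fix the parameters and the open signs. The multilinear polynomial $M_{f'}$ agrees with $f'$ on sign vectors. Lemma 3.1, applied independently for each $i$, gives
$$
\mathbb E_xf=\mathbb E_\omega M_{f'}\big((Y_{i,g})_{i,g}\big).
$$
Apply (1) with $m=0$ and $y=Y$, and expand each $Y$ into monomials.

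Fix $T$ and a choice of monomials. By Appendix C, only terms in which the queries of $T$ within a segment carry distinct indices survive. Each $\omega$ then occurs at most once in each of its two segments. The contribution therefore vanishes unless, for all $g<h$, the family $\{\omega_{i,g,h,\ell}\}_{i,\ell}$ is queried equally often in segments $g$ and $h$. Keep only these balanced choices, and apply Lemma 3.3(i) and (ii).

Up to a uniform error of $2^{-99B}$, this expresses $\bar f$ as a combination of functions $\bar F$ of mass $G^{O(k)}$. Each program $F$ has the same load and the same open queries as $f$. It has at most $4k/G$ random queries in each segment, and all its means are multiples of $\delta$.

The random signs of $F$ split into at most $G^2$ *classes* $e$. These are the private signs of one segment, $e=\{g\}$, and the signs shared by two segments, $e=\{g,h\}$. Each random query reads one class. Let $w_e$ be the number of queries of class $e$, omit classes with $w_e=0$, and put $w(\mathcal A)=\sum_{e\in\mathcal A}w_e$. By balance,
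$$
\sum_{e\ni g}w_e\le 8k/G\quad\text{for every segment }g. \tag{3}
$$
The remaining steps are carried out for each $F$.

### Step 2: Tables

Let $\Gamma=1024$ and $\lambda=176\,\Gamma^2G$. A *table* for class $e$ is a list of $2^{\lambda w_e}$ rows, each an assignment of values to the signs of the class. The tables are chosen in Step 4.

Let $E_e$ denote the true expectation over class $e$, and let $Q_e$ denote the average over the rows of its table. Applying $Q_e$ turns the queries of $e$ into fixed factors that depend on a new parameter, the row number. Its intervals are the segments in $e$. By (3), all the row numbers together increase the load by at most
$$
8\lambda k/G=1408\,\Gamma^2B/G\le2^{-j-1}B .
$$
This is the increase allowed at level $j+1$. With $\mathbb E_{\rm par}$ denoting expectation over the parameters of $F$, expand
$$
\bar F=\sum_{\mathcal A}F_{\mathcal A},\qquad 
F_{\mathcal A}=\mathbb E_{\rm par}\prod_{e\in\mathcal A}(E_e-Q_e)\prod_{e\notin\mathcal A}Q_e\,F. \tag{4}
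$$
If $w(\mathcal A)\le k/2$, then $F_{\mathcal A}$ is a signed sum of at most $2^{G^2}$ expected programs of level $j+1$. The other terms will be neglected.

### Step 3: Certificates for the neglected terms

Divide the segments into $\Gamma$ consecutive *groups* of equal size. A *region* is a set of one or two groups. A class *belongs to* the region formed by the groups that contain its segments.

A certificate is indexed by three items: a region $R$; a set $\mathcal B$ of classes belonging to $R$ with $w(\mathcal B)\ge k/(4\Gamma^2)$; and a mode, $E_e$ or $Q_e$, for each class outside $\mathcal B$. There are $2^{O(G^2)}$ certificates.

Let $U$ be the product, over the groups of $R$, of one entry of the matrix product of the group. These entries are specified by at most four indices in $\{1,\dots,d\}$. We now classify the variables in $U$, counting among the parameters the row numbers of the classes in mode $Q_e$. An interval is *inside* if it is contained in a group of $R$.

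- A parameter is *inner* if all its intervals are inside.
- If an interval meets a group of $R$ without being contained in it, we use a fresh copy of the parameter on the intersection. These copies are *boundary* parameters. Each such intersection contains an endpoint of its group, so the boundary parameters have at most $2^{12B}$ joint values.
- The other parameters occurring in $U$, and the signs in mode $E_e$ occurring in $U$, are *outer*.

With uniformly random entry indices, the certificate is
$$
\Phi(s)=\mathbb E_{\text{indices, boundary, outer}}\Big(\mathbb E_{\rm inner}\prod_{e\in\mathcal B}(E_e-Q_e)\,U\Big)^2\ \ge0 .
$$
It has the following three properties.

**(a)** *$\Phi$ is a signed sum of at most $4^{G^2}$ expected programs of level $j+1$. Each has at most $16k/\Gamma$ random queries, even if the table entries are counted as random signs.*

Write the square as a product of two copies. The copies have independent inner parameters, and independent signs or row numbers for $\mathcal B$. Each outer or boundary parameter has one interval in each copy, so every parameter still has at most two intervals.

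The entries are selected by factors $e_ae_b^\top$ placed between and around the groups. Each entry index is a parameter that occurs in two of these factors, and the load at these factors is at most $2B$. A group has at most $4k/\Gamma$ random queries, and the number of open queries at most doubles.

**(b)** *If all table rows are independent samples from the true distributions, then the mean of $\Phi(s)$ over the tables is at most $2^{-44B}$.*

The error of an average of $r$ independent samples has second moment at most $1/r$ times that of one sample. Apply this successively to the independent tables of $\mathcal B$. Since $|U|\le1$, the resulting bound is $2^{-\lambda w(\mathcal B)}\le2^{-44B}$.

**(c)** *If $\Phi(s)\le2^{-28B}$ for all certificates and $w(\mathcal A)>k/2$, then $|F_{\mathcal A}(s)|\le2^{G^2-52B}$.*

Call a region *heavy* if the classes of $\mathcal A$ that belong to it have weight at least $k/(4\Gamma^2)$. We claim that there are 13 pairwise disjoint heavy regions. Otherwise, a maximal disjoint family provides at most 24 groups that meet every heavy region. There are at most $\Gamma^2$ regions, so (3) would give
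$$
w(\mathcal A)\le24\cdot8k/\Gamma+k/4\le k/2 .
$$

Let $R_1,\dots,R_{13}$ be such regions, and let $\mathcal B_i$ be the classes of $\mathcal A$ that belong to $R_i$. In (4), expand $E_e-Q_e$ for all the other classes of $\mathcal A$. This gives at most $2^{G^2}$ terms, each with definite modes outside $\bigcup_i\mathcal B_i$.

In one such term, expand the matrix product over the entry indices of the chosen groups. The entries of the intervening products are bounded by one. The classes of $\mathcal B_i$ and the inner parameters of $R_i$ occur only in $R_i$. The term is therefore bounded in absolute value by $\mathbb E\prod_{i=1}^{13}g_i$, where
$$
g_i=\sum_{\rm indices}\ \max_{\rm boundary}\Big|\mathbb E_{\rm inner}\prod_{e\in\mathcal B_i}(E_e-Q_e)\,U_i\Big| .
$$
Each $g_i$ depends only on its outer variables. A parameter has at most two intervals, and a class has at most two segments. Hence each variable is outer for at most two regions. For the corresponding certificate $\Phi_i$,
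$$
(\mathbb Eg_i^2)^{1/2}\le d^4\,2^{6B}\,\Phi_i(s)^{1/2}\le2^{-4B}.
$$
Finner's inequality bounds the term by $2^{-52B}$, which proves (c).

### Step 4: Choosing the tables

Fixing the table entries one at a time would require too many recursive calls. Instead, we move all their means together in small steps, as in the polarizing walks of Chattopadhyay et al. (2019).

There are $N\le2^{O(B)}$ table entries, and we may assume that $N\ge1$. For $m\in[-1,1]^N$, let $V(m)\ge0$ be the sum of the expectations of all certificates, when $s$ is fair and the entries are independent signs with means $m$. Put $\tau=2^{-43B}$ and
$$
H_t(m)=V(m)+\frac{\tau}{N(1-\delta^2)^t}\sum_{i=1}^N(1-m_i^2).
$$
Start at the true means $m^0$. By (b), $H_0(m^0)\le2\tau$. We construct vectors $m^t\in[-1,1]^N$, with coordinates in $\delta\mathbb Z$, such that
$$
H_{t+1}(m^{t+1})\le H_t(m^t)+5\cdot2^{-48B}. \tag{5}
$$

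Suppose that $H_t(m^t)\le3\tau$ and that $m^t$ is not a sign vector. Then $1-(m_i^t)^2\ge\delta$ for some $i$, which forces $t\le\delta^{-2}\ln(3N/\delta)=2^{O(\sqrt B)}$. Over this many steps, the increments in (5) total less than $\tau$. Thus (5) preserves the bound $3\tau$, and the process stops after $2^{O(\sqrt B)}$ steps. The resulting tables satisfy
$$
\mathbb E_s\Phi(s)\le3\tau\quad\text{for every certificate}. \tag{6}
$$

It remains to perform one step. Let $\chi_i=\mathbf 1\{|m^t_i|<1\}$, take new fair signs $s'$, and put
$$
y_i=\delta\chi_is'_i,\qquad\varphi(s')=H_{t+1}(m^t+y).
$$
Since $V$ is multilinear and $1-m_i^2-\delta^2\chi_i\le(1-\delta^2)(1-m_i^2)$, we have $\mathbb E\varphi\le H_t(m^t)$. Also, $\varphi$ is nonnegative and has degree at most $B/2$. Hence $\|\varphi\|_2\le3^{B/2}\cdot3\tau\le2^{-42B}$.

Apply Lemma 3.3 to the table entries in the programs of (a). Here $s'$ is the open family, and $s$ is regarded as random. The term indexed by $T$ carries the factor $\delta^{|T|}$ and has $|T|$ open queries. Delete the terms with $|T|>q_0$, noting that $\delta^{q_0}\le2^{-60B}$, and apply Lemma 3.3(ii).

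Up to a uniform error of $2^{-58B}$, this writes $V(m^t+y)$ as a combination $u(s')$ of mass $G^{O(k)}$. Its programs have at most $32k/\Gamma+2^{j+1}q_0\le k/2$ random queries, so they have level $j+1$.

Compute $\tilde u$ and its tests $\psi$ recursively. Let $\tilde\varphi$ be $\tilde u$ plus the second term of $H_{t+1}(m^t+y)$, which is an explicit affine function of $s'$. By (2), the difference $\varphi-\tilde\varphi$ is at most $2^{-48B}$ in $L^2$, and at most $2^{-48B}$ in absolute value whenever $s'$ passes the tests. In particular, $\|\tilde\varphi\|_2\le2^{-40B}$. Define
$$
P=\tilde\varphi+2^{30B}\Big(\tilde\varphi^2+\sum_\psi\psi^2\Big).
$$
There are at most $2^{2B}$ tests, so $\mathbb EP\le H_t(m^t)+3\cdot2^{-48B}$.

The function $P$ is a combination, of mass $2^{O(B)}$, of expected programs with at most $4B/\log_2B$ queries. Lemma 3.2 computes its conditional expectations, given any coordinates of $s'$, within $2^{-48B}/(2N)$ in time $2^{O(B)}$. This requires no recursive call. Fixing the coordinates one at a time, we find $s'$ with
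$$
P(s')\le H_t(m^t)+4\cdot2^{-48B}.
$$

Since $\tilde\varphi+2^{30B}\tilde\varphi^2\ge-2^{-30B}/4$, this implies $\sum_\psi\psi(s')^2\le2^{-60B}$. Hence $s'$ passes the tests, and
$$
\varphi(s')\le\tilde\varphi(s')+2^{-48B}\le P(s')+2^{-48B}.
$$
Taking $m^{t+1}=m^t+y$ proves (5).

### Step 5: Output and running time

With the tables fixed, apply the algorithm recursively to every $F_{\mathcal A}$ with $w(\mathcal A)\le k/2$, and to every certificate. Let $\tilde f$ be the sum of the resulting $\tilde F_{\mathcal A}$, weighted by the coefficients from Step 1. The tests are those returned by these calls, together with all the short sums $\tilde\Phi$.

The inherited tests satisfy (i) by induction. By (2), (6) and Bonami's inequality,
$$
\|\tilde\Phi\|_2\le3^{B/2}\cdot3\tau+2^{-49B}\le2^{-40B}.
$$
This proves (i).

If $s$ passes all the tests, then (2) gives $\Phi(s)\le2^{-30B}+2^{-50B}\le2^{-28B}$ for every certificate. Property (c) then bounds the neglected terms. Adding their contribution, the recursive errors and the error of Step 1 gives
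$$
|\bar f(s)-\tilde f(s)|\le G^{O(k)}S_{j+1}2^{-52B}.
$$
The masses and the number of tests are likewise at most $G^{O(k)}S_{j+1}$. We may therefore take $S_j=G_j^{ck_j}S_{j+1}$ for an absolute constant $c$. For $G_0$ large,
$$
\log_2S_0\le cB\sum_{j\ge0}\frac{\log_2G_j}{G_j}\le B .
$$
This proves (ii).

A call at level $j$ makes $G^{O(k)}2^{O(\sqrt B)}=G^{O(k)}$ recursive calls. By the same convergent series, there are $2^{O(B)}$ calls in total.

The dimension never changes, and the load never exceeds $3B$. At each of the $O(\log\log B)$ levels, the numbers of factors and of parameters are multiplied by at most a constant and increased by $O(G^2)$. New matrix entries are $0$, $\pm1$ or scaled cumulants, and new means are multiples of $\delta$. Hence all programs have size $2^{O(B)}$. Each call does $2^{O(B)}$ work outside its recursive calls, which gives the stated running time. ∎

## E Proof of Theorem 3.5

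Choose $B=O(1+k+\log(\text{size}/\varepsilon))$ such that $f$ has level $0$, size at most $2^B$, and $\varepsilon\ge2^{-B}$. There are no open signs. Every test in Lemma 3.4 is therefore a constant, and it is passed by (i). Thus $|\mathbb Ef-\tilde f|\le2^{-51B}$. Evaluate each term of $\tilde f$ within $2^{-3B}$ by Lemma 3.2. The total time is $2^{O(B)}$. ∎

## F Proof of Lemma 4.1

We work with formal power series in $z$. Give a cycle $\pi$ the weight $\mathrm w(\pi)=\alpha z^{|\pi|}\prod_{(a,b)\in\pi}A_{ab}$, and extend the weight multiplicatively to families. For a vertex set $U$, let $\rho(U)$ be the total weight of the families avoiding $U$, divided by $P_\alpha(zA)$. Differentiation and inclusion–exclusion give
$$
z\frac{d}{dz}\log P_\alpha(zA)=\sum_\pi|\pi|\,\mathrm w(\pi)\rho(V(\pi)),\qquad
\rho(U)=\sum_{\mathcal H}(-1)^{|\mathcal H|}\mathrm w(\mathcal H)\rho(V(\mathcal H)).
$$
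Here $V(\cdot)$ is the vertex set, and $\mathcal H$ ranges over families of disjoint cycles that all meet $U$.

*Layers.* By iteration, $k[z^k]\log P_\alpha(zA)$ is a signed sum over sequences of nonempty layers of total length $k$. The first layer is a single cycle. Cycles within a layer are disjoint, and each later cycle meets the preceding layer.

Account for the factor $|\pi|$ by choosing a root on the first cycle. If a later cycle meets the preceding layer in $r\ge1$ vertices, use the identity
$$
1=r\sum_{p=0}^{r-1}\binom{r-1}{p}\frac{(-1)^p}{p+1}.
$$
That is, choose one of the $r$ vertices as the root and *mark* $p$ of the others, with weight $(-1)^p/(p+1)$. Attach the cycle to the occurrence of its root in the preceding layer, which we call its *parent*. Flag an occurrence in the preceding layer as *hit* if its vertex is marked in the current layer.

*Shapes.* Forgetting the vertex labels leaves a *shape*. This is a tree of rooted cycles with $k$ nodes, in which each node is the parent of at most one cycle. In depth-first order, a shape is encoded by four bits per node: whether it is a parent, last in its cycle, marked, or hit. There are therefore at most $16^k$ shapes, each with an explicit coefficient of absolute value at most one.

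For each shape, we must sum $\prod_vA_{a(v),a(v^+)}$, where $v^+$ follows $v$ in its cycle, over the labelings $a$ such that

1. labels within each layer are distinct;
2. the root of each attached cycle has the label of its parent;
3. the marked nodes of each layer and the hit nodes of the preceding layer have the same set of labels.

*Traces.* Traverse the shape as a closed walk, going around the cycle attached to a node before leaving that node. Each node corresponds to the step that leaves it. Under condition 2, the product above equals $\prod_{t=1}^kA_{a_t,a_{t+1}}$, where $a_t$ is the label of the node of step $t$ and $a_{k+1}=a_1$.

The conditions are imposed with independent families of signs indexed by the vertices.

For condition 1, each layer has a family with common mean $b$, queried once at each of its nodes. The coefficient of $b^k$ in the expectation is the required indicator. It is extracted by interpolation as in Appendix C.

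For condition 2, each pair of a root and its parent has a fair family, queried at these two nodes.

For condition 3, each pair of consecutive layers has a fair family, queried at the marked and hit nodes concerned. Given condition 1, its expectation is the required indicator.

Each node receives at most five queries, and the sum over $a_1,\dots,a_k$ is a trace of the stated form. ∎

## G Proof of Lemma 4.2

Let $\mathcal S$ be the convex domain of complex symmetric matrices $Q$ with $A:=\operatorname{Re}Q\succ0$. For a complex symmetric matrix, the entrywise real part is also the Hermitian part. Let $\phi(y)$ be a finite product of factors $(1+(v^\top y)^2)e^{-(v^\top y)^2}$ with $v\in\mathbb R^n$. Define
$$
L(Q)=\int_{\mathbb R^n} e^{-y^\top Qy/2}\phi(y)\,dy,\qquad C(Q)=\frac1{L(Q)}\int_{\mathbb R^n} yy^\top e^{-y^\top Qy/2}\phi(y)\,dy .
$$
We show by induction on the number of factors that, throughout $\mathcal S$,
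$$
L(Q)\ne0\quad\text{and}\quad\|W\|\le1,\quad\text{where }W=I-2A^{1/2}C(Q)A^{1/2}. \tag{7}
$$
The norm bound is equivalent to $C^*AC\preceq\operatorname{Re}C$. For $\phi=1$ we have $C=Q^{-1}$, and equality holds.

Assume (7). For $x\ne0$, the function $\operatorname{Re}x^*C(Q)x$ is pluriharmonic and nonnegative on $\mathcal S$, and it is positive at real $Q$. It is therefore positive everywhere. Hence $C$ is invertible and $\operatorname{Re}C^{-1}\succeq\operatorname{Re}Q$.

Fix $Q$ and $v$. The function
$$
\Sigma(q)=C(Q+qvv^\top)^{-1}-Q-qvv^\top
$$
is holomorphic for $\operatorname{Re}q>0$, with $\operatorname{Re}\Sigma\succeq0$. Put $R=\operatorname{Re}\Sigma(2)$ and $\Theta(\zeta)=\Sigma\big(2(1+\zeta)/(1-\zeta)\big)$. For $0<r<1$,
$$
4\Sigma'(2)=\Theta'(0)=\frac1{\pi r}\int_0^{2\pi}\operatorname{Re}\Theta(re^{i\theta})\,e^{-i\theta}d\theta,
$$
and the mean of $\operatorname{Re}\Theta$ on this circle is $R$. The Cauchy–Schwarz inequality, followed by $r\to1$, gives
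$$
2|x^*\Sigma'(2)x'|\le(x^*Rx)^{1/2}(x'^*Rx')^{1/2}. \tag{8}
$$

Multiplying $\phi$ by the factor for $v$ applies $1-2\partial_q$, at $q=2$, to both integrals evaluated at $Q+qvv^\top$. From now on, write $C=C(Q+2vv^\top)$ and $c=v^\top Cv$, so that $\operatorname{Re}c\ge0$. Since $\partial_qC=-C(vv^\top+\Sigma')C$, the new quantities are
$$
L_1(Q)=(1+c)L(Q+2vv^\top)\ne0,\qquad C_1(Q)=C+CNC,\qquad N=\frac{2(vv^\top+\Sigma'(2))}{1+c}.
$$

Let $H=2vv^\top+R$, so that $\operatorname{Re}C^{-1}=A+H$. By (8) and $|1+c|\ge1$,
$$
|x^*Nx'|\le(x^*Hx)^{1/2}(x'^*Hx')^{1/2}.
$$
For $W_0=I-2A^{1/2}CA^{1/2}$, the identities $\operatorname{Re}C=C^*(A+H)C=C(A+H)C^*$ give
$$
I-W_0^*W_0=4A^{1/2}C^*HCA^{1/2},\qquad I-W_0W_0^*=4A^{1/2}CHC^*A^{1/2}.
$$
The new matrix in (7) is $W_1=W_0-2A^{1/2}CNCA^{1/2}$. For unit vectors $x,x'$, put $t=|x^*W_0x'|$. Then
$$
|x^*W_1x'|\le t+\tfrac12(1-|W_0^*x|^2)^{1/2}(1-|W_0x'|^2)^{1/2}\le t+\tfrac12(1-t^2)\le1 .
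$$
This completes the induction.

Now put $w_l=2\sqrt2/(\pi(2l-1))$. Then
$$
\sum_{l\ge1}w_l^2=1,\qquad\cosh y=\prod_{l\ge1}(1+w_l^2y^2/2). \tag{9}
$$
Thus $\prod_ie^{-y_i^2/2}\cosh y_i$ is a pointwise limit of admissible functions $\phi\le1$, and the integrals $L$ converge locally uniformly on $\mathcal S$. The limit is positive at real $Q$, so by Hurwitz's theorem it has no zeros.

Finally, let $\|J\|<1/2$ and $K=J+I/2$. Then $K^*K\prec\operatorname{Re}K$, so $K$ is invertible and $Q=K^{-1}-I\in\mathcal S$. The limiting integral at this $Q$ is
$$
\int e^{-y^\top K^{-1}y/2}\prod_i\cosh y_i\,dy=(2\pi)^{n/2}\det(K)^{1/2}e^{n/4}Z(J).
$$
Hence $Z(J)\neq0$. ∎

## H Proof of Theorem 4.3

Approximate the midpoint of the spectrum within $\gamma/4$ by a rational number, and subtract this multiple of $I$. We may then assume that $\|J\|\le(1-\gamma/2)/2$.

By Lemma 4.2, $\log Z(zJ)=\sum_{k\ge1}a_kz^k$ is holomorphic for $|z|<(1-\gamma/2)^{-1}$. Its real part is at most $n/4$ there. Carathéodory's coefficient inequality gives $|a_k|\le(n/2)(1-\gamma/2)^k$. Truncation at some $K=O(\gamma^{-1}\log(2n/(\gamma\varepsilon)))$ therefore changes the value at $z=1$ by at most $\varepsilon/3$.

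For a finite vector $u$ with $|u|\le1$, put $a_k(u)=[z^k]\log P_{1/2}(zJ\otimes uu^\top)$. By Wick's formula,
$$
P_{1/2}(zJ\otimes uu^\top)=\mathbb E\prod_{i,l}(1+zu_l^2y_i^2/2),\qquad Z(zJ)=\mathbb E\prod_i\cosh(\sqrt z\,y_i),
$$
where $y\sim\mathcal N(0,J)$. Coefficient by coefficient, these are polynomial identities in $J$. They therefore hold for every symmetric $J$, with the moments defined by Wick's formula. By (9), $a_k(u)\to a_k$ as $u$ runs through the truncations of $w$.

For two such vectors $u$ and $u'$, the trace norm of $J\otimes(uu^\top-u'u'^\top)$ is at most $2n|u-u'|$. Changing one factor at a time in Lemma 4.1 gives $|a_k(u)-a_k(u')|\le2nkC^k|u-u'|$. Passing to the limit,
$$
|a_k(u)-a_k|\le2nkC^k|u-w| .
$$
Since $\sum_{l>M}w_l^2\le1/(2M)$, we can compute a rational $u\in\mathbb R^M$ with $|u|\le1$ and $|u-w|\le M^{-1/2}$. Taking $M=(n/\varepsilon)^22^{O(K)}$ makes the total error in $a_1,\dots,a_K$ at most $\varepsilon/3$.

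By Lemma 4.1, each $a_k(u)$ is a combination, of mass at most $nMC^k$, of expected programs of dimension $nM$ with at most $5k$ queries. Theorem 3.5 evaluates $\sum_{k\le K}a_k(u)$ within $\varepsilon/3$ in time polynomial in the input length, $2^K$ and $1/\varepsilon$. ∎

## I Proof of Theorem 5.1

Take $c=1/(2C)$. By Lemma 4.1, the $k$th coefficient of $\log\operatorname{per}(I+zA)$ is at most $n2^{-k}$ in absolute value. The series therefore converges for $|z|<2$, and its exponential is $\operatorname{per}(I+zA)$ there. It suffices to compute $O(\log(2n/\varepsilon))$ coefficients. Representing complex numbers by real $2\times2$ blocks preserves operator norms and queries, so Theorem 3.5 applies to the real and imaginary parts of each trace. ∎

# References

Barvinok, A. (2016). *Combinatorics and Complexity of Partition Functions*. Springer.

Bauerschmidt, R. and Bodineau, T. (2019). A very simple proof of the LSI for high temperature spin systems. *Journal of Functional Analysis*, 276.

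Bencs, F., Huang, B., Lee, D. Z., Liu, K. and Regts, G. (2025). On zeros and algorithms for disordered systems: mean-field spin glasses. Preprint.

Cartier, P. and Foata, D. (1969). *Problèmes combinatoires de commutation et réarrangements*. Springer.

Chattopadhyay, E., Hatami, P., Hosseini, K. and Lovett, S. (2019). Pseudorandom generators from polarizing random walks. *Theory of Computing*, 15.

Eldan, R., Koehler, F. and Zeitouni, O. (2022). A spectral condition for spectral gap: fast mixing in high-temperature Ising models. *Probability Theory and Related Fields*, 182.

Finner, H. (1992). A generalization of Hölder's inequality and some probability inequalities. *Annals of Probability*, 20.

Galanis, A., Kalavasis, A. and Kandiros, A. V. (2024). On sampling from Ising models with spectral constraints. arXiv:2407.07645.

Kunisky, D. (2024). Optimality of Glauber dynamics for general-purpose Ising model sampling and free energy approximation. *Proceedings of SODA*.

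Marcus, A. W., Spielman, D. A. and Srivastava, N. (2015). Interlacing families II: mixed characteristic polynomials and the Kadison–Singer problem. *Annals of Mathematics*, 182.

O'Donnell, R. (2014). *Analysis of Boolean Functions*. Cambridge University Press.

Patel, V. and Regts, G. (2017). Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. *SIAM Journal on Computing*, 46.

Pisier, G. (1981). Remarques sur un résultat non publié de B. Maurey. *Séminaire d'Analyse Fonctionnelle 1980–1981*, École Polytechnique.

Smolyak, S. A. (1963). Quadrature and interpolation formulas for tensor products of certain classes of functions. *Doklady Akademii Nauk SSSR*, 148.

Viennot, G. X. (1986). Heaps of pieces, I: basic definitions and combinatorial lemmas. In *Combinatoire énumérative*. Springer.

Weitz, D. (2006). Counting independent sets up to the tree threshold. *Proceedings of STOC*.

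Yi, Z. (2026). Diffuse Gaussian truncation for deterministic approximate counting. arXiv:2609.04079.

Yin, Y. and Zhang, X. (2026). Deterministic approximate counting beyond bounded degree. arXiv:2611.41741.
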